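\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\nc}{\newcommand}
\nc{\CA}{\mathcal A} \nc{\CG}{\mathcal G} \nc{\CK}{\mathcal K}
\nc{\CL}{\mathcal L} \nc{\CP}{\mathcal P} \nc{\CT}{\mathcal T}
\nc{\CX}{\mathcal X} \nc{\CY}{\mathcal Y} \nc{\CZ}{\mathcal Z}
\nc{\FS}{\mathcal{FS}} \nc{\YD}{\mathcal{YD}}
\nc{\BC}{\mathbb C} \nc{\BN}{\mathbb N} \nc{\BQ}{\mathbb Q}
\nc{\BR}{\mathbb R} \nc{\BZ}{\mathbb Z}
\nc{\ff}{\mathbf f} \nc{\dU}{\dot U}
\nc{\Hom}{\operatorname{Hom}} \nc{\Tor}{\operatorname{Tor}}
\nc{\Ker}{\operatorname{Ker}} \nc{\Ima}{\operatorname{Im}}
\nc{\Rep}{\operatorname{Rep}}
\nc{\lra}{\longrightarrow}
\nc{\jl}{{}^p\!\jmath_!} \nc{\js}{{}^p\!\jmath_*}

\begin{document}

\title[Integrable factorizable sheaves]{Localization of modules over
Lusztig's quantum group.\\ Integrable factorizable sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

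\subsection{} Finkelberg and Schechtman \cite{fs} realize a category of quantum
group modules by perverse sheaves on configuration spaces of the complex line.
If the parameter $\zeta$ is not a root of unity, they obtain all finite
dimensional weight modules. At a root of unity (of order prime to $6$) they
obtain the graded modules over the small quantum group, and the divided powers
are lost. Here we give such a realization for Lusztig's quantum group with
divided powers, for every $\zeta$ and over every commutative ring $k$.

Chapter 1 introduces the category $\FS(\Omega)$ of factorizable sheaves over a
factorizable algebra $\Omega$ with coefficients in $k$.

Chapter 2 attaches to $\Omega$ a braided Hopf algebra $A$. It shows that the
vanishing cycles functor $\Phi$ identifies $\FS(\Omega)$ with a category of
crossed $A$-modules.

Chapter 3 shows that $\Phi$ takes fusion to the braided tensor product.

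In Chapter 4 we construct a particular algebra $\Omega^L$ and impose a local
condition on sheaves over it. Let $\CA^{mi}_\mu$ be the space of configurations
of $m$ points of color $i$, with the weight $\mu$ placed at the origin. It is a
closed subspace of the spaces on which a factorizable sheaf $\CX$ lives, see
\ref{restr}. We call $\CX$ {\em integrable} if
\begin{equation}\label{integrable}
\Phi\bigl(\CX|_{\CA^{mi}_\mu}\bigr)=0\quad
\text{for all $i,\mu$ such that } m:=\langle i,\mu\rangle+1\geq0 .
\end{equation}
Let $\Rep_\zeta$ be the category of modules over Lusztig's form $\dU_k$ which
have finitely many weights. Our main result is

\subsection{Theorem}\label{main}
{\em For every root datum of finite type, every commutative ring $k$ and every
unit $\zeta\in k$, the functor $\Phi$ induces an equivalence of braided tensor
categories
$$
\FS(\Omega^L)^{int}\overset{\sim}{\lra}\Rep_\zeta ,
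$$
where the left hand side is the full subcategory of integrable sheaves.}

As usual, the braidings depend on a choice of fractional powers of $\zeta$, see
\ref{notations}. Three cases deserve mention.

(i) $k$ is a field of characteristic $0$ and $\zeta$ is not a root of unity.
For constructible sheaves, integrability is then the finiteness condition of
\cite{fs}, and we recover the generic case of their theorem.

(ii) $\zeta$ is a root of unity. We get the big quantum group, with no
restriction on the order of $\zeta$ or on the characteristic. The small quantum
group is obtained from another choice of $\Omega$, see \ref{small}.

(iii) $\zeta=1$ and $k$ is a field. The constructible integrable sheaves give
the finite dimensional rational representations of the split reductive group
over $k$ (cf. \cite{j}, II.1.20).

The hypothesis of finite type cannot be dropped. We show in \ref{affine} that
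the statement fails for affine $\mathfrak{sl}_2$.

\subsection{} The theorem of \cite{fs} was extended to more roots of unity and
more fields in \cite{bfs}, and to derived categories in characteristic $0$ in
\cite{gl}, Theorem 29.2.3. Both concern the small quantum group. Gaitsgory
\cite{g} introduced a factorization algebra for Lusztig's form in characteristic
$0$. Our $\Omega^L$ is an integral counterpart of its Verdier dual. It is
explained in \cite{gl}, 0.3 (see also \cite{cf}) that factorization modules over
that algebra give the ``mixed'' quantum group, which has divided powers on one
side only, and that the functor from $\Rep_\zeta$ to them is not an equivalence.
What \ref{main} adds is the intrinsic description (\ref{integrable}) of the
image, together with arbitrary coefficients and parameters. We deal with abelian
categories only.

Several ideas in the proof come from elsewhere. The passage between
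factorizable algebras and Hopf algebras through the real and imaginary
directions is found in \cite{g}, \cite{gl} (following Lurie) and in Kapranov
and Schechtman \cite{kas}. The introduction of \cite{kas} indicates, without
proof, that crossed modules can be described in the same way. Chapter 2 proves
this over a ring, using the gluing method of MacPherson and Vilonen \cite{mv}
and the theory of Hopf bimodules \cite{bd}. The computation of the braiding in
Chapter 3 mirrors the two tensor products of \cite{bd} and \cite{s}. In
Chapter 4 we use the principle that a Borel module extends to the group once it
extends to each minimal parabolic (\cite{cps}, \cite{ak}), and the Schur algebra
approach to Kempf vanishing \cite{w}. We prove the versions that we need.

\subsection{Notations}\label{notations}
We fix a commutative ring $k$, a finite set $I$, a lattice $X$ and linearly
independent elements $i'\in X$, $i\in I$. For $\alpha=\sum a_ii$ put
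$\alpha'=\sum a_ii'$ and $|\alpha|=\sum a_i$. We write $\mu\leq\lambda$ if
$\lambda-\mu=\alpha'$ with $\alpha\in\BN[I]$.

We also fix a symmetric bicharacter $b:X\times X\to k^\times$. For homogeneous
elements $x,y$ of $X$-graded modules, $b(x,y)$ is its value on their weights.
The rule $x\otimes y\mapsto b(x,y)\,y\otimes x$ makes $X$-graded $k$-modules a
braided category. Hopf algebras and their modules are taken in this category.

In Chapter 4, $X$ is the weight lattice of a root datum of type $(I,\cdot)$ in
the sense of \cite{l}. We put $i\cdot\mu=\frac{i\cdot i}{2}\langle i,\mu\rangle$,
extend this additively in $i$, and require $b(i',\mu)=\zeta^{i\cdot\mu}$. The
bicharacter $\zeta^{\lambda\cdot\mu}$ of \cite{fs} is an example. The
equivalence of abelian categories in \ref{main} uses only the values
$b(i',\mu)$, so it needs no root of $\zeta$.

\bigskip
\begin{center}{\bf CHAPTER 1. Category $\FS(\Omega)$}\end{center}

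\section{Configuration spaces}

\subsection{}\label{perv}
For a locally closed $Z\subset\BC$ and $\alpha\in\BN[I]$, let $\CA^\alpha(Z)$ be
the space of effective $I$-colored divisors of degree $\alpha$ on $Z$. Put
$\CA^\alpha=\CA^\alpha(\BC)$. Given a finite, possibly empty, set of
{\em marked points} in $\BC$, we stratify $\CA^\alpha$ by the multiplicities at
the marked points and the pattern of multiplicities elsewhere.

A {\em complex} is a bounded complex of sheaves of $k$-modules whose cohomology
is locally constant on the strata. No finiteness is required of the stalks.
Tensor products of complexes are derived. A complex is {\em perverse} if, at the
points of each stratum of complex dimension $d$, its stalks lie in degrees
$\leq-d$ and its costalks lie in degrees $\geq d$. Perverse sheaves form a stack
and obey the formalism of \cite{bbd}, 1.4 and 2.1.

A perverse sheaf $\CK$ is {\em flat} if $\CK\otimes N$ is perverse for each
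$k$-module $N$. In that case $\CK\boxtimes\CK'$ is perverse for each perverse
$\CK'$. Indeed, costalks are the compactly supported cohomology of small conical
neighborhoods, so stalks and costalks both obey the K\"unneth formula.

\subsection{Transport}\label{transport}
A complex on $Y\times[0,1]$ whose cohomology is constant along $[0,1]$ is pulled
back from $Y$ (\cite{ks}, 2.7.8). Its restrictions to the two ends are thus
identified, compatibly with morphisms and tensor products. We call this
identification {\em transport}. In particular, isotopies of the plane act on
all the sheaves and factorization isomorphisms below.

\subsection{Local systems $\CL$}\label{lines}
Let $D=\sum\mu_x\,x$ and $E=\sum\nu_y\,y$ be $X$-valued divisors with disjoint
supports. Consider the families $\varphi=(\varphi_{xy})$ of real numbers such
that $x-y\in\BR\, e^{\pi\sqrt{-1}\varphi_{xy}}$. Let $\CL(D,E)$ be the free
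$k$-module of rank one generated by symbols $[\varphi]$ with the relations
$$
[\varphi+n]=\prod_{x,y} b(\mu_x,\nu_y)^{-n_{xy}}\,[\varphi],\qquad n_{xy}\in\BZ .
$$
Continuous variation of $\varphi$ makes $\CL$ a local system. It extends across
collisions within $D$ or within $E$, since $b$ is bimultiplicative. Canonically
$\CL(D,E)=\CL(E,D)$ and $\CL(D+D',E)=\CL(D,E)\otimes\CL(D',E)$. We regard a
colored divisor as $X$-valued by giving the color $i$ the weight $-i'$.

\section{Factorizable sheaves}

\subsection{Definition}
{\em A {\em factorizable algebra} $\Omega$ consists of flat perverse sheaves
$\Omega^\alpha$ with perfect stalks on the spaces $\CA^\alpha$ without marked
points, where $\Omega^0=k$, and of isomorphisms
$$
\Omega(D+E)\cong\Omega(D)\otimes\Omega(E)\otimes\CL(D,E)
$$
over the spaces of pairs of disjoint divisors. These must be associative,
commutative and unital.}

Here $\Omega(D+E)$ denotes the inverse image under $(D,E)\mapsto D+E$, and so on.

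\subsection{Definition}
{\em Let the marked points $z_s$ carry weights $\lambda_s\in X$, and put
$\Lambda=\sum\lambda_sz_s$. A {\em factorizable complex} $\CX$ consists of
complexes $\CX^\alpha$ on the spaces $\CA^\alpha$ and of associative and unital
isomorphisms
\begin{equation}\label{fact}
\CX(D+E)\cong\Omega(D)\otimes\CX(E)\otimes\CL(D,E+\Lambda)
\end{equation}
over the spaces of pairs in which $D$ avoids $E$ and the marked points. It is a
{\em factorizable sheaf} if all $\CX^\alpha$ are perverse.}

Except in Chapter 3, the origin is the only marked point. If its weight is
$\lambda$, we denote the category of factorizable sheaves by $\FS_\lambda$.
Adding the divisor $\beta\cdot0$ is a closed embedding
$\sigma:\CA^\gamma\to\CA^{\gamma+\beta}$, and $\sigma_*$ embeds $\FS_\lambda$
fully into $\FS_{\lambda+\beta'}$. We take the union of the $\FS_\lambda$ over
each coset of $\sum\BZ i'$ in $X$, and let $\FS(\Omega)$ be the direct sum of
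these unions.

\subsection{}\label{restr}
For a complex $\CK$ on $\CA^\alpha$ put
$$
\Phi(\CK)=R\Gamma_c\bigl(\CA^\alpha([0,\infty)),\CK\bigr).
$$
This is the real model of the vanishing cycles at the origin which is used in
\cite{fs}, 12.6. For $\CX\in\FS_\lambda$ put
$\Phi(\CX)=\bigoplus\Phi(\CX^\alpha)$, the summand $\alpha$ having the weight
$\lambda-\alpha'$.

For $\mu=\lambda-\beta'$ we define $\CX|_{\CA^\gamma_\mu}$ to be the complex
$\sigma^*\CX^{\gamma+\beta}$. It does not change when $\lambda$ is increased.
So it makes sense for all $\mu$ in the coset of $\lambda$, and for the other
$\mu$ we set it equal to $0$. This explains (\ref{integrable}).

\subsection{}\label{descent}
Let $\alpha\neq0$. Suppose that perverse sheaves $\CX^\beta$ and their
factorization isomorphisms are given for $|\beta|<|\alpha|$. The addition maps
in (\ref{fact}) with $D\neq0$ are local homeomorphisms which cover
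$\CA^\alpha-\{0\}$. The right hand sides of (\ref{fact}) are perverse by
\ref{perv}. Two decompositions of a divisor have a common refinement, so
associativity and commutativity provide descent data. We obtain a perverse sheaf
$\CX^\circ$ on $\CA^\alpha-\{0\}$. To give $\CX^\alpha$ with its factorization
isomorphisms is the same as to give a perverse extension of $\CX^\circ$.

The same holds for $\Omega$, with the main diagonal in place of the origin.

\bigskip
\begin{center}{\bf CHAPTER 2. Functor $\Phi$}\end{center}

\section{Boxes}

For a factorizable complex $\CX$, or for $\CX=\Omega$, put
$H(Z)=\bigoplus_\alpha R\Gamma_c(\CA^\alpha(Z),\CX^\alpha)$. It is covariant for
open embeddings and contravariant for closed ones. The two kinds of maps commute
in cartesian squares.

\subsection{Lemma}\label{excision}
{\em Let $Z'$ be open or closed in $Z$. Suppose that $C=Z-Z'$ contains no marked
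point and is homeomorphic to a product $Y\times[0,\infty)$. Then the map between
$H(Z')$ and $H(Z)$ is an isomorphism.}

{\bf Proof.} Filter $\CA^\alpha(Z)$ by the degree $\gamma$ of the part of a
divisor lying in $C$. The pieces are
$\CA^{\alpha-\gamma}(Z')\times\CA^\gamma(C)$. Projecting to the first factor, we
must show that $R\Gamma_c(\CA^\gamma(C),\CK)=0$ if $\gamma\neq0$ and the
cohomology of $\CK$ is locally constant on the diagonal strata. The shift along
$[0,\infty)$ gives a proper map
$h:\CA^\gamma(C)\times[0,\infty)\to\CA^\gamma(C)$ which preserves these strata.
The identity of $R\Gamma_c(\CK)$ factors through $R\Gamma_c(h^*\CK)$. The latter
vanishes, since $h^*\CK$ is constant along $[0,\infty)$. $\Box$

\subsection{}\label{boxes}
A {\em box} is a set $J+\sqrt{-1}K$, where $J\subset\BR$ is an open interval,
possibly unbounded, and $K$ is a compact interval or a point. By
\ref{excision}, the complexes $H(Q)$ for all boxes $Q$ containing the marked
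points are canonically isomorphic. Denote them by $\Psi(\CX)$. We put
$$
A=\Psi(\Omega)=\bigoplus A_\alpha,\qquad B=\Psi(\CX)=\bigoplus B_\alpha ,
$$
where $A_\alpha$ has the weight $-\alpha'$ and $B_\alpha$ has the weight
$\lambda-\alpha'$. The index $+$ will denote the part of degree $\neq0$.

Say that a box $Q$ {\em precedes} $Q'$ if it lies entirely to the right of $Q'$
or entirely above $Q'$. In this case we trivialize $\CL$, for divisors in $Q$
and $Q'$, by
$$
\varphi_{xy}=\arg(x-y)/\pi\in(-\tfrac12,1),\qquad x\in Q,\ y\in Q' .
$$
Suppose that each of $Q_1,\dots,Q_r$ precedes the later ones, and that their
union contains the marked point. Then factorization and the K\"unneth formula
give $H(\coprod Q_s)=H(Q_1)\otimes\dots\otimes H(Q_r)$. The factor is $B$ for the
box with the marked point and $A$ for the others.

\subsection{Lemma}\label{criterion}
{\em {\em (a)} Suppose that the $\Omega^\beta$ satisfy the axioms for
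$|\beta|<|\alpha|$, and let $\Omega^\alpha$ be any perverse extension as in
\ref{descent}. Then $A_\alpha$ lies in cohomological degree $0$, and it is flat
if and only if $\Omega^\alpha$ is.

{\em (b)} A factorizable complex $\CX$ is perverse if and only if $B$ lies in
cohomological degree $0$. It is then flat if and only if $B$ is.}

In particular, for a factorizable algebra the modules $A_\alpha$ are perfect and
flat, hence projective of finite rank.

{\bf Proof.} We first prove (b) assuming (a), by induction on $|\alpha|$. Let
$\iota$ be the embedding of the origin and $O=\CA^\alpha(\BR)-\{0\}$. Let $\CG$
be the direct image with compact supports of $\CX^\alpha$ under the map
$\CA^\alpha\to\CA^\alpha(\BR)$ which takes imaginary parts. There are triangles
\begin{equation}\label{triangles}
R\Gamma_c(O,\CX^\alpha)\to B_\alpha\to\iota^*\CX^\alpha,\qquad
\iota^!\CX^\alpha\to B_\alpha\to R\Gamma(O,\CG).
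\end{equation}
The first comes from the box $\BR$. For the second, note that $\CX^\alpha$ and
$\CG$ are conic under dilations. For a conic complex, $R\Gamma$ is the stalk at
the vertex and $R\Gamma_c$ is the costalk (cf. \cite{ks}, 3.7.5). Hence
$R\Gamma(\CG)=\CG_0=B_\alpha$, and the costalk of $\CG$ at $0$ is
$R\Gamma_c(\CG)=R\Gamma_c(\CX^\alpha)=\iota^!\CX^\alpha$.

By induction $\CX^\alpha$ is perverse off the origin. A stratum of complex
dimension $d$ meets $O$ in real dimension $d$, so $R\Gamma_c(O,\CX^\alpha)$ lies
in degrees $\leq0$. A stalk of $\CG$ on $O$ is a tensor product of some
$A_\gamma$ and one $B_\beta$ with $|\beta|<|\alpha|$. So $\CG|_O$ is a sheaf, and
$R\Gamma(O,\CG)$ lies in degrees $\geq0$. Now (\ref{triangles}) shows that
$\CX^\alpha$ is perverse exactly when $B_\alpha$ lies in degree $0$. The same
argument for $\CX^\alpha\otimes N$ gives the claim about flatness.

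For (a), let $O$ be the complement of the main diagonal in $\CA^\alpha(\BR)$.
Everything is constant along translations. Hence (\ref{triangles}) holds with
$A_\alpha$, $\iota^*\Omega^\alpha[-1]$ and $\iota^!\Omega^\alpha[1]$. The stalks
of $\CG$ on $O$ are products of modules $A_\beta$ with $|\beta|<|\alpha|$, and
the argument is the same. $\Box$

\subsection{Hopf structures}\label{hopf}
Two boxes placed side by side embed openly into a longer box. This gives maps
$$
A\otimes A\to A,\qquad A\otimes B\to B,\qquad B\otimes A\to B .
$$
Two boxes placed one above the other form a closed subset of a taller box. This
gives maps
$$
A\to A\otimes A,\qquad B\to A\otimes B,\qquad B\to B\otimes A .
$$
Three boxes in a row, or in a column, show that $A$ is an algebra and a
coalgebra, and that $B$ is a bimodule and a bicomodule.

Now take a $2\times2$ array of boxes, named by the points of the compass.
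Extension by zero along the rows commutes with restriction along the columns.
Listing the boxes by columns gives the order NE, SE, NW, SW. Listing them by rows
gives NE, NW, SE, SW. The two trivializations of $\CL$ differ only for the pair
SE, NW. For this pair they are $[\varphi]$ and $[\varphi+1]$ respectively, with
$-\frac12<\varphi<0$. By \ref{lines} we get
\begin{equation}\label{compat}
\Delta(xy)=\sum b(x_{(2)},y_{(1)})\,x_{(1)}y_{(1)}\otimes x_{(2)}y_{(2)} ,
\end{equation}
for the products and coproducts of all the above kinds.

Thus $A$ is a connected graded bialgebra, hence a Hopf algebra with a bijective
antipode $S$. Moreover $B$ is a {\em Hopf bimodule}: a bimodule and a bicomodule
in which (\ref{compat}) holds for each action and each coaction.

\subsection{}
Let $A^e=A\otimes A$, with the ordinary tensor product algebra and coalgebra
structures, reversed on the second factor. Then $B$ is a left module and a left
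comodule over $A^e$. Using the tensor and cotensor products, put
$$
{}_!B_\alpha=(A^e_+\otimes_{A^e}B)_\alpha,\qquad
{}_*B_\alpha=(A^e_+\,\square_{A^e}B)_\alpha .
$$
These depend only on the $B_\beta$ with $|\beta|<|\alpha|$. The actions and
coactions give maps
$$
{}_!B_\alpha\overset{u}{\lra}B_\alpha\overset{w}{\lra}{}_*B_\alpha .
$$
Likewise we have ${}_!A_\alpha\to A_\alpha\to{}_*A_\alpha$, where
${}_!A_\alpha=(A_+\otimes_AA_+)_\alpha$ and
${}_*A_\alpha=(A_+\square_AA_+)_\alpha$. By (\ref{compat}), in both cases the
composition $wu$ is determined by the structure in lower degrees.

\subsection{Lemma}\label{sequences}
{\em For a factorizable sheaf and $\alpha\neq0$ there are natural exact
sequences
$$
0\to H^{-1}\iota^*\CX^\alpha\to{}_!B_\alpha\overset{u}{\lra}B_\alpha
\to H^0\iota^*\CX^\alpha\to0,
$$
$$
0\to H^0\iota^!\CX^\alpha\to B_\alpha\overset{w}{\lra}{}_*B_\alpha
\to H^1\iota^!\CX^\alpha\to0 .
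$$
In the setting of {\em \ref{criterion}(a)} the same holds for $A_\alpha$, with
$\iota^*\Omega^\alpha[-1]$ and $\iota^!\Omega^\alpha[1]$.}

{\bf Proof.} By (\ref{triangles}), we must compute $H^0_c(O,\CX^\alpha)$ and
$\Gamma(O,\CG)$. Cover $O$ by the open sets $O(d)$, $d>0$, of divisors which
avoid $\pm d$ and are not contained in $(-d,d)$. By \ref{boxes},
$R\Gamma_c(O(d),\CX^\alpha)=(A^e_+\otimes B)_\alpha$. An intersection of $p+1$
of these sets gives $(A^e_+\otimes(A^e)^{\otimes p}\otimes B)_\alpha$. The maps
of extension by zero are products and actions. So the \v Cech complex gives
$H^0_c(O,\CX^\alpha)={}_!B_\alpha$.

The sections of $\CG$ over the same open sets are given by the same formulas.
Indeed, exhaust the open intervals by compact ones $K_s$. The sections of $\CG$
over $\CA^\alpha(\coprod K_s)$ form the degree $\alpha$ part of
$H(\coprod(\BR+\sqrt{-1}K_s))$, and the transition maps are isomorphisms. The
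restriction maps are now coproducts and coactions. So the sheaf axiom gives
$\Gamma(O,\CG)={}_*B_\alpha$.

For $\Omega$, use instead the sets of divisors which avoid $d\in\BR$ and have
points on both sides of $d$. $\Box$

\section{Gluing}

\subsection{Theorem}\label{bimodules}
{\em The functor $\Psi$ is an equivalence between $\FS_\lambda$ and the category
of Hopf bimodules over $A$ with weights $\leq\lambda$.}

{\bf Proof.} We truncate both structures to the degrees $|\alpha|\leq n$ and use
induction on $n$. For $n=0$ both categories consist of $k$-modules. The
different $\alpha$ with $|\alpha|=n$ do not interact, so we fix one. The
induction step takes up the rest of the section.

\subsection{}\label{subquot}
Let $\jmath$ be the embedding of $\CA^\alpha-\{0\}$. Consider the perverse
extensions $\CP$ of the sheaves $\CX^\circ$ of \ref{descent}, including the
skyscrapers $\iota_*N$. Write $\Psi(\CP)$ for the corresponding module
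$B_\alpha$. By \ref{criterion}, $\Psi$ preserves short exact sequences of such
sheaves, and $\Psi(\iota_*N)=N$.

The stalk of $\jl\CX^\circ$ at the origin has no cohomology in degrees $-1,0$.
The costalk of $\js\CX^\circ$ has none in degrees $0,1$. By \ref{sequences},
$\Psi$ therefore takes $\jl\CX^\circ\to\CP\to\js\CX^\circ$ to
$$
{}_!B_\alpha\overset{u}{\lra}\Psi(\CP)\overset{w}{\lra}{}_*B_\alpha .
$$
The cokernel of $\jl\CX^\circ\to\CP$ and the kernel of $\CP\to\js\CX^\circ$ are
skyscrapers. This has two consequences.

(a) Each submodule of $\Psi(\CP)$ containing $\Ima u$ comes from a subsheaf of
$\CP$ which extends $\CX^\circ$.

(b) Each submodule of $\Ker w$ comes from a skyscraper subsheaf of $\CP$.

\subsection{Full faithfulness}
Let $\CP,\CP'$ extend $\CX^\circ,\CY^\circ$. A morphism $\CP\to\CP'$ which
vanishes off the origin has an image $\iota_*N$, and $N$ is the image of the
induced map on $\Psi$. This proves faithfulness.

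Now let a morphism of truncated Hopf bimodules be given, with the component
$g:\Psi(\CP)\to\Psi(\CP')$. By induction its lower components give a map
$\CX^\circ\to\CY^\circ$. The fiber product $\CZ$ of $\CP$ and $\CP'$ over
$\js\CY^\circ$ is an extension of $\CX^\circ$. The map
$\CP\oplus\CP'\to\js\CY^\circ$ is onto off the origin, so its image is an
extension of $\CY^\circ$. Hence $\Psi$ preserves this fiber product.

Since $g$ commutes with $w$ and $u$, its graph lies in $\Psi(\CZ)$ and contains
$\Ima u$. By \ref{subquot}(a) the graph comes from a subsheaf $\CZ'\subset\CZ$.
The projection $\CZ'\to\CP$ is an isomorphism off the origin and on $\Psi$, so it
is an isomorphism. The resulting morphism $\CP\to\CP'$ induces $g$.

\subsection{Essential surjectivity}
Let $B$ be a truncated Hopf bimodule. By induction its lower part comes from
sheaves $\CX^\beta$, and these define $\CX^\circ$. We must realize
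$(B_\alpha,u,w)$ by an extension of $\CX^\circ$. The composition $wu$ depends
only on the lower part, so it agrees with the composition for any extension.

Choose a free module $N_0$ mapping onto $H^1\iota^!\jl\CX^\circ$. Since $N_0$ is
free, this map is an element of $\Hom(\iota_*N_0,\jl\CX^\circ[1])$. It defines an
exact sequence
$$
0\to\jl\CX^\circ\to\CP_0\to\iota_*N_0\to0
$$
with $H^1\iota^!\CP_0=0$. Let $u_0,w_0$ be the maps attached to $\CP_0$. Then
$u_0$ is injective and $w_0$ is surjective.

Choose a surjection $\pi:N\to B_\alpha$ with $N$ free, and a map
$s:N\to\Psi(\CP_0)$ with $w_0s=w\pi$. The map
$$
{}_!B_\alpha\oplus N\lra\Psi(\CP_0\oplus\iota_*N),\qquad
(x,y)\mapsto(u_0x+sy,\ y)
$$
is injective. By \ref{subquot}(a) its image is $\Psi(\CP_1)$ for an extension
$\CP_1$. The maps attached to $\CP_1$ are $u_1x=(x,0)$ and
$w_1(x,y)=w(ux+\pi y)$. So the kernel of the surjection
$(u,\pi):\Psi(\CP_1)\to B_\alpha$ lies in $\Ker w_1$. The quotient of $\CP_1$
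given by \ref{subquot}(b) realizes $(B_\alpha,u,w)$. Theorem \ref{bimodules} is
proved. $\Box$

\section{Crossed modules}

\subsection{}\label{crossed}
A {\em crossed} (or Yetter--Drinfeld) module is a left $A$-module $M$ with a left
coaction $\delta(x)=\sum x_{(-1)}\otimes x_{(0)}$ such that
\begin{equation}\label{yd}
\delta(ax)=\sum b(a_{(2)},x_{(-1)})\,b(a_{(3)},x)\,b(a_{(3)},a_{(2)}x_{(0)})\
a_{(1)}x_{(-1)}S(a_{(3)})\otimes a_{(2)}x_{(0)} .
\end{equation}
The crossed modules whose weights lie in a finite union of sets
$\{\mu\leq\lambda\}$ form a tensor category $\YD(A)$. Its braiding is
\begin{equation}\label{braiding}
x\otimes y\mapsto\sum b(x_{(0)},y)\,x_{(-1)}y\otimes x_{(0)} .
\end{equation}

We use the following theorem (\cite{bd}, Sections 3 and 4, with left and right
exchanged). For a Hopf bimodule $B$, let $M$ be the module of coinvariants of the
right coaction. Then the right action gives $M\otimes A\cong B$, with the
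diagonal left action on $M\otimes A$. The left coaction restricted to $M$ and the
left action on $B/BA_+\cong M$ make $M$ a crossed module. The functor
$B\mapsto M$ is an equivalence, and it takes $\otimes_A$ to $\otimes$.

\subsection{}\label{bar}
Let $N$ be a right and $N'$ a left $A$-module, one of them flat over $k$.
Consider the complex
$$
C_p=\bigoplus_{d_0>\dots>d_p}N\otimes A^{\otimes p}\otimes N' ,
$$
where the $d_s$ run through an open interval and label the $p+1$ tensor signs.
The differential is the alternating sum of the maps which omit one $d_s$ and
multiply the two adjacent factors. Then $H_p(C)=\Tor^A_p(N,N')$.

Indeed, suppose that $N$ is flat. The complex with $A$ in place of $N$ resolves
$N'$: a cycle is contracted by prefixing $1\otimes$, with a label larger than all
those which occur in it. Its terms have the form $A\otimes P$, so they are
acyclic for $N\otimes_A(-)$. Applying this functor gives $C$.

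\subsection{Theorem}\label{phi}
{\em {\em (a)} For $\CX\in\FS(\Omega)$, the complex $\Phi(\CX)$ is naturally
isomorphic to the crossed module $M$ attached to $\Psi(\CX)$. Thus
$\Phi:\FS(\Omega)\to\YD(A)$ is an equivalence.

{\em (b)} Let $A_{\leq\gamma}$ be the quotient of $A$ by the sum of the
$A_\beta$ with $\gamma-\beta\notin\BN[I]$. Then}
$$
H^{-p}\Phi\bigl(\CX|_{\CA^\gamma_\mu}\bigr)\cong
\Tor_p^A(A_{\leq\gamma},M)_{\mu-\gamma'} .
$$

{\bf Proof.} (a) Cover the complement of $\CA^\alpha([0,\infty))$ in
$\CA^\alpha(\BR)$ by the sets of divisors which avoid $d<0$ and have a point to
the left of $d$. The \v Cech complex with compact supports is the complex
\ref{bar} for the pair $B,A_+$. Since $B\cong M\otimes A$, its homology is $BA_+$
in degree $0$. Hence $\Phi(\CX)=B/BA_+=M$, compatibly with the left action. Now
apply \ref{bimodules} and \ref{crossed}.

(b) Let $A'$ be the kernel of $A\to A_{\leq\gamma}$, and let
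$\lambda-\alpha'=\mu-\gamma'$. Cover the complement of $\sigma(\CA^\gamma)$ in
$\CA^\alpha([0,\infty))$ by the sets of divisors which avoid $d>0$ and whose part
to the right of $d$ has a degree $\beta$ with $\gamma-\beta\notin\BN[I]$. By
\ref{excision} and (a) we have $H([0,d))=M$. So the \v Cech complex is the
complex \ref{bar} for the pair $A',M$, and it computes $\Tor^A(A',M)$. Its map to
$\Phi(\CX)=M$ is the action. Comparing the long exact sequence of compactly
supported cohomology with that of $0\to A'\to A\to A_{\leq\gamma}\to0$ gives the
result. $\Box$

If $k$ is a field, then $\CX$ is constructible (has finite dimensional stalks) if
and only if the weight spaces of $M$ are finite dimensional. This follows from
(a), from the case $\gamma=0$ of (b), and from factorization.

\bigskip
\begin{center}{\bf CHAPTER 3. Tensor structure}\end{center}

\section{Fusion}

\subsection{}
Let $\CX_s\in\FS_{\lambda_s}$, $1\leq s\leq n$, be flat, and let $z=(z_s)$ be
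distinct points of the open unit disk. Locally on $\CA^\alpha$ a divisor is
$D+\sum E_s$, with $E_s$ near $z_s$ and $D$ away from all the $z_s$. Take the
tensor product of $\Omega(D)$, of the translates to $z_s$ of the $\CX_s(E_s)$,
and of the lines $\CL$ for all pairs among the divisors $D$,
$E_s+\lambda_sz_s$. These products are perverse by flatness, and they descend as
in \ref{descent}. We get a factorizable sheaf $g_z(\CX_1,\dots,\CX_n)$ with the
marked points $z_s$. It is locally constant in $z$ in the sense of
\ref{transport}.

Let $\kappa:\BC\to\BC$ be a radial map which collapses $\{|t|\leq1\}$ to $0$, is
a homeomorphism of the complement onto $\BC-\{0\}$, and is the identity for
$|t|\geq2$. It induces proper maps $\CA^\alpha\to\CA^\alpha$. The {\em fusion} of
the $\CX_s$ at $z$ is $\kappa_*g_z$. This is the description, by a specialization
map, of the nearby cycles as $z$ shrinks to $0$ (cf. \cite{fs}, Section 11).

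Fusion is a factorizable complex with the weight $\sum\lambda_s$ at the origin.
Indeed, let $D$ lie outside the closed unit disk and avoid $E$. The linear
homotopy from the identity to $\kappa$ keeps the points of $D$ distinct from each
other and from those of $E+\Lambda$. So it transports
$\Omega(D)\otimes\CL(D,E+\Lambda)$ to
$\Omega(\kappa D)\otimes\CL(\kappa D,\kappa E+\kappa\Lambda)$. Proper base change
and the projection formula now give (\ref{fact}), which also implies smoothness
along the strata. Using a box which contains $\{|t|\leq2\}$, we see that
$\Psi(\kappa_*g_z)=\Psi(g_z)$, with the same structure maps.

\subsection{}
Let $\CX_1\odot\CX_2$ be the fusion at real points $z_1>z_2$. The unit is
$\Omega\in\FS_0$. The braiding is the transport along a clockwise half-turn of
the two points.

To define associativity, take real points $z_1>z_2>z_3$. Let $\kappa'$ be a
rescaled copy of $\kappa$ which collapses a small disk containing two adjacent
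points, and which is the identity near the third point and outside the unit
disk. Then $\kappa\kappa'=\kappa$. By base change, $\kappa'_*g_z$ is the sheaf
$g$ formed from the fusion of these two sheaves and the third one. So both
bracketings are identified with the triple fusion, and the space of real ordered
triples is contractible.

\subsection{Theorem}\label{tensor}
{\em The fusion of flat factorizable sheaves is a flat factorizable sheaf. There
are natural isomorphisms
$\Phi(\CX_1\odot\CX_2)\cong\Phi(\CX_1)\otimes\Phi(\CX_2)$ in $\YD(A)$ which
respect the unit, the associativity and the braiding.}

{\bf Proof.} Put $B_s=\Psi(\CX_s)=M_s\otimes A$. Cover $\CA^\alpha(\BR)$ by the
sets of divisors which avoid $d$, for $z_2<d<z_1$. By \ref{bar},
$$
\Psi(g_z)=B_1\otimes^L_AB_2=M_1\otimes B_2 .
$$
This is a flat module in degree $0$, so the first claim follows from
\ref{criterion}. The surjection $B_1\otimes B_2\to\Psi(g_z)$ comes from two boxes
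side by side. It respects the outer actions, and by the $2\times2$ argument of
\ref{hopf} it respects the diagonal coactions. So $\Psi(g_z)=B_1\otimes_AB_2$ as
a Hopf bimodule. Also $\Psi(\Omega)=A$. For three factors, our identifications
commute with the surjection from $B_1\otimes B_2\otimes B_3$ given by three boxes
in a row. This gives the compatibility with the unit and the associativity.

For the braiding put $z_1=-z_2=\frac12e^{-\pi\sqrt{-1}\,t}$, $0\leq t\leq1$. Two
boxes side by side give a map to $\Psi(g_z)$ from $B_1\otimes B_2$ if
$t<\frac12$, and from $B_2\otimes B_1$ if $t>\frac12$. For $0<t<1$, two boxes one
above the other give a map $\rho:\Psi(g_z)\to B_2\otimes B_1$. All these maps
commute with transport. Let $x\in M_1$ and $y\in M_2$. The $2\times2$ argument at
$t=\frac14$ and at $t=\frac34$ gives respectively
$$
\rho(x\otimes y)=\sum b(x_{(0)},y)\,x_{(-1)}y\otimes x_{(0)},\qquad
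\rho(y\otimes x)=\sum y\,x_{(-1)}\otimes x_{(0)} ,
$$
with the products taken in $B_2$. The second formula holds for all $x\in B_1$.
Composing it with the projection $B_2\to M_2$, we see that $\rho$ is injective on
$\Psi(g_z)=M_2\otimes B_1$.

Write $\triangleright$ for the action on the crossed module $M_2$. In $B_2$ we
have $ay=\sum b(a_{(2)},y)(a_{(1)}\triangleright y)a_{(2)}$. Substituting this in
the first formula, we get
$$
\rho(x\otimes y)=
\rho\Bigl(\sum b(x_{(0)},y)\,(x_{(-1)}\triangleright y)\otimes x_{(0)}\Bigr).
$$
So the half-turn is (\ref{braiding}). The coherence axioms for $\odot$ follow,
since $\Phi$ is faithful. $\Box$

\subsection{}\label{nonflat}
Over a field every object is flat. In general, every crossed module $M$ with
weights $\leq\lambda$ is a quotient of a flat one. Indeed, a comodule with
weights $\leq\lambda$ is a module over the graded dual of $A$. So it is a
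quotient of a sum $N$ of free such modules truncated to the weights
$\leq\lambda$. Formula (\ref{yd}) makes $A\otimes N$ a crossed module, which is
$k$-projective and maps onto $M$.

We extend $\odot$ to all of $\FS(\Omega)$ by right exactness, using flat
presentations. By \ref{phi} and \ref{tensor} this is well defined, and $\Phi$ is
an equivalence of braided tensor categories.

\bigskip
\begin{center}{\bf CHAPTER 4. Integrable sheaves}\end{center}

\section{Algebra $\Omega^L$}

\subsection{}\label{lusztig}
Let $R=\BZ[v,v^{-1}]$ act on $k$ by $v\mapsto\zeta$, and put
$v_i=v^{i\cdot i/2}$. We use the following facts from \cite{l}.

(a) The integral form $\ff$ is the $R$-algebra generated by the divided powers
$\theta_i^{(n)}$. Each $\ff_\alpha$ is free of finite rank. It is a bialgebra for
$b(i',j')=v^{i\cdot j}$, with
$\Delta\theta_i^{(n)}=\sum_{s+t=n}v_i^{st}\theta_i^{(s)}\otimes\theta_i^{(t)}$.
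It has no nonzero primitive elements with $|\alpha|\geq2$. There is an
antiautomorphism $\tau$ fixing the $\theta_i^{(n)}$ (\cite{l}, 1.2, 1.4, 14.4).

(b) The modified form $\dU$ over $R$ has the triangular decomposition
$\dU1_\mu\cong\ff^-\otimes\ff^+$. A module over $\dU_k=k\otimes_R\dU$ is an
$X$-graded $k$-module with two graded actions $x\mapsto x^\pm$ of $\ff$ which obey
the following relations. The images $E_i^{(a)}$ and $F_j^{(c)}$ of the divided
powers commute for $i\neq j$. On the weight $\mu$,
\begin{equation}\label{ef}
E_i^{(a)}F_i^{(c)}=\sum_t
\begin{bmatrix}a-c+\langle i,\mu\rangle\\ t\end{bmatrix}_i
F_i^{(c-t)}E_i^{(a-t)} ,
\end{equation}
and the same holds with $E,F$ exchanged and $\mu$ replaced by $-\mu$ in the
binomial coefficient (\cite{l}, 23.2, 31.1).

(c) In finite type, the basis $\{x^*\}$ dual to an $R$-basis $\{x\}$ of
$\ff_\gamma$ under Lusztig's bilinear form lies in $\ff_\gamma$. This is the
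integrality of the quasi-$R$-matrix (\cite{l}, 4.1.2, 24.1.6).

\subsection{}
We define $\Omega^L$ over $R$ by induction on $|\alpha|$. In degree $i$ it is the
constant sheaf $R[1]$. For $|\alpha|\geq2$, \ref{descent} gives a sheaf off the
main diagonal. We extend it by $\js$ if $\alpha\in\BN i$ for some $i$, and by
$\jmath_{!*}$ otherwise. The next lemma shows that the induction can be
continued.

\subsection{Lemma}\label{omega}
{\em These sheaves are flat, and $\Psi(\Omega^L)\cong\ff$ as a bialgebra.}

{\bf Proof.} Suppose that this holds in the degrees below $|\alpha|$. Then the
maps $wu:{}_!A_\alpha\to{}_*A_\alpha$ for $A$ and for $\ff$ are identified.

If $\alpha$ involves at least two colors, then $A_\alpha=\Ima(wu)$ by
\ref{sequences}. The same is true of $\ff_\alpha$, because $u$ is surjective and
$w$ is injective by \ref{lusztig}(a).

If $\alpha=ni$, then $A_\alpha={}_*A_\alpha$ by \ref{sequences}. The elements
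$e_s=v_i^{-s(s-1)/2}\theta_i^{(s)}$ satisfy $\Delta e_n=\sum e_s\otimes e_{n-s}$.
So $\sum_{0<s<n}c_s\,e_s\otimes e_{n-s}$ lies in the cotensor product exactly
when all the $c_s$ are equal. Hence $w$ is bijective for $\ff_\alpha$ as well.

In both cases $A_\alpha\cong\ff_\alpha$ compatibly with $u$ and $w$, that is,
with products and coproducts. Flatness follows from \ref{criterion}(a). $\Box$

The stalks are perfect because $R$ is regular noetherian. From now on $\Omega^L$
denotes the extension of scalars to $k$. It is a factorizable algebra with
$A=k\otimes_R\ff$.

\section{Rank one}

\subsection{}
In this section $\dU_k$ is the algebra for $\mathfrak{sl}_2$ with the parameter
$v_i$, and weights are integers. We call a module {\em finite} if it has finitely
many weights. Let $D=\bigoplus kF^{(a)}$, where $F^{(a)}$ has degree $a$ and
weight $-2a$. Let $D_{\leq m}=D/D_{>m}$. The Weyl module $V(n)$ is $D_{\leq n}$
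with its generator placed in weight $n$.

The highest and the lowest weight of a nonzero finite module are opposite.
Indeed, if $y$ has the lowest weight $-p\leq0$, then $F^{(p)}E^{(p)}y=y$ by
\ref{lusztig}(b), so $p$ is a weight. The symmetric statement holds for the
highest weight.

For a graded $D$-module $N$, or a bounded complex of such modules, consider the
condition
\begin{equation}\label{wall}
(D_{\leq m}\otimes^L_DN)_{-m-1}=0\quad\text{for all } m\geq0 .
\end{equation}

\subsection{Theorem}\label{rank one}
{\em {\em (a)} A graded $D$-module with weights bounded above satisfies
{\em (\ref{wall})} if and only if it is the restriction of a finite
$\dU_k$-module.

{\em (b)} Let $f:N\to N'$ be a $D$-linear map of finite $\dU_k$-modules which
raises weights by $c\geq0$. If $c=0$, then $f$ is $\dU_k$-linear. If $c>0$, then
$f=0$.}

{\bf Proof.} {\em Step 1.} Consider the part of degree $d$ in
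$D_{\leq m}\otimes^L_DD_{\leq n}$. If $d\leq n$, we may replace $D_{\leq n}$ by
$D$, and we get $(D_{\leq m})_d$. Likewise we get $(D_{\leq n})_d$ if $d\leq m$.
So this part is $0$ if $\min(m,n)<d\leq\max(m,n)$, and it is $k$ if $m=n=d$.

The weight $-m-1$ in $D_{\leq m}\otimes^L_DV(n)$ corresponds to $d=(m+n+1)/2$.
Hence $V(n)\otimes P$ satisfies (\ref{wall}) for each $k$-module $P$. So does
every object of the triangulated category $\CT_n$ generated by the
$V(p)\otimes P$, $p\leq n$, in the derived category of graded $D$-modules.

{\em Step 2.} A finite $\dU_k$-module $N$ with weights $\leq n$ lies in $\CT_n$.
Indeed, the kernel and the cokernel of the $\dU_k$-linear map
$V(n)\otimes N_n\to N$ have weights $<n$, and we use induction.

{\em Step 3.} A bounded complex $N$ which satisfies (\ref{wall}) and has
cohomology in weights $\leq n$ lies in $\CT_n$. Indeed, let $m\geq\max(n,0)$. The
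weights of $D_{>m}\otimes^L_DN$ are at most $n-2m-2<-m-1$. So (\ref{wall}) says
that $N_{-m-1}$ is acyclic. If $n<0$, this gives $N=0$. If $n\geq0$, we may
replace $N$ by its subquotient in the weights from $-n$ to $n$. The action then
gives a map $V(n)\otimes N_n\to N$. Its cone satisfies (\ref{wall}) and has
cohomology in weights $<n$, and we use induction.

{\em Step 4.} Let $S_n$ be the quotient of $\dU_k$ by the idempotents $1_p$ with
$|p|>n$. In $S_m$ we have $1_{-m}=F^{(m)}1_mE^{(m)}$. So the kernel of
$S_m\to S_{m-1}$ is spanned by the elements $F^{(a)}1_mE^{(c)}$ with
$0\leq a,c\leq m$. Over $R$ they act linearly independently on $V(m)$. Hence they
form a basis over $R$, and by base change over any $k$. By (\ref{ef}),
$1_mE^{(m)}F^{(c)}$ equals $1_mE^{(m-c)}$ in $S_m$ for $c\leq m$, and it vanishes
for $c>m$.

It follows that $S_n\otimes^L_DN$ has a filtration whose layer number $m\leq n$
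is a sum of $m+1$ copies of $(D_{\leq m}\otimes^L_DN)_{-m}$. (In this tensor
product $S_n1_p$ is paired with $N_p$.) Let $N=V(p)$ with $p\leq n$. By Step 1,
with $d=(m+p)/2$, only the layer $m=p$ survives, and $S_n\otimes^L_DV(p)$ is a
free module of rank $p+1$. It maps onto $V(p)$, hence isomorphically. Therefore
the natural map $N\to S_n\otimes^L_DN$ is an isomorphism for all $N\in\CT_n$.
With Steps 1--3, this proves (a) and the case $c=0$ of (b).

{\em Step 5.} Let $c>0$, and let $N(c)$ be $N$ with the weights raised by $c$.
For large $n$ the map $f$ factors through $S_n\otimes_DN(c)$. This module is
filtered by quotients of sums of the modules $(D_{\leq m}\otimes_DN)_{-m-c}$.
Each of these is a quotient of $(D_{\leq m+c-1}\otimes_DN)_{-m-c}$, which is zero
by (\ref{wall}). $\Box$

\section{Equivalence}

\subsection{}\label{induction}
Fix $i\in I$. Let $D=\bigoplus_nA_{ni}$, and let $\dU_i$ be the corresponding
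rank one algebra. The inclusion $D\subset A$ is split by the Hopf algebra map
which kills the other colors, and $A_{\leq mi}=D_{\leq m}$. By the structure
theorem for Hopf modules (\cite{bd}, 3.3.3), $A\cong K\otimes D$ as a right
$D$-module, with $K$ projective over $k$. Applying $\tau$, we see that $A$ is
projective as a left $D$-module too.

Write $K=\bigoplus K^\gamma$ according to the degree $\gamma\in\BN[I-\{i\}]$ in
the other colors. Each $K^\gamma$ has finite rank. It suffices to check this over
$\BQ(v)$. There $K=A/A\theta_i$ is a highest weight module on which $F_i$ is
locally nilpotent by the Serre relations. So $K^\gamma$ is an integrable
$\dU_i$-module with weights bounded above and finite dimensional weight spaces,
and it is finite dimensional.

Let $N$ be a finite $\dU_i$-module. By the triangular decomposition,
$A\otimes_DN$ is the module induced from $N$ to the algebra generated by all the
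$F_j^{(c)}$ and by the $E_i^{(a)}$. It is the direct sum of the finite
$\dU_i$-modules $K^\gamma\otimes N$, and
\begin{equation}\label{ind}
E_i^{(a)}(\theta_j^{(c)}\otimes y)=\theta_j^{(c)}\otimes E_i^{(a)}y
\qquad(j\neq i).
\end{equation}

An {\em $i$-string} of a graded $A$-module is the sum of its weight spaces over a
coset of $\BZ i'$. It is a $D$-module, graded by $\langle i,\cdot\rangle$.

\subsection{Lemma}\label{strings}
{\em A sheaf $\CX\in\FS(\Omega^L)$ is integrable if and only if, for every $i$,
each $i$-string of $M=\Phi(\CX)$ satisfies {\em (\ref{wall})}.}

{\bf Proof.} Fix $i$. For $\nu\in X$ with $\langle i,\nu\rangle=-m-1<0$ put
$$
t(\nu)=(D_{\leq m}\otimes^L_AM)_\nu,\qquad
s(\nu)=(D_{\leq m}\otimes^L_DM)_\nu .
$$
By \ref{phi}(b) with $\nu=\mu-mi'$, condition (\ref{integrable}) for $i$ says
that all $t(\nu)$ vanish. Condition (\ref{wall}) says that all $s(\nu)$ vanish.

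We have $s(\nu)=(P\otimes^L_AM)_\nu$, where $P=D_{\leq m}\otimes_DA$. Filter $P$
by the degree in the colors other than $i$. The layers are sums of modules
$P^\gamma$ on which $A$ acts through $D$, and $P^0=D_{\leq m}$. Only finitely
many layers contribute to $s(\nu)$, since the weights of $M$ are bounded above.

By means of $\tau$, the layer $P^\gamma$ is the finite $\dU_i$-module
$K^\gamma\otimes V(m)$. Its elements of degree $\beta$ have the
$\mathfrak{sl}_2$-weight $m-\langle i,\beta'\rangle$. By Step 2 of
\ref{rank one}, it is built by finitely many cones from modules
$D_{\leq p}\otimes Q$. Here $Q$ is a $k$-module placed in a degree
$\beta\in\gamma+\BZ i$ with $p=m-\langle i,\beta'\rangle$. Then
$\langle i,\nu+\beta'\rangle=-p-1$, so this module contributes
$Q\otimes^Lt(\nu+\beta')$.

Thus the cone of $s(\nu)\to t(\nu)$ is built from complexes
$Q\otimes^Lt(\nu+\beta')$ with $\gamma\neq0$. If all $t$ vanish, so do all $s$.
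Otherwise choose $\nu$ with $t(\nu)\neq0$ whose class modulo $\BZ i'$ is maximal.
Then $s(\nu)=t(\nu)\neq0$. $\Box$

\subsection{}\label{functor}
From here to the end of the section the datum is of finite type. We define a
tensor functor $\Rep_\zeta\to\YD(A)$. The action is $x\mapsto x^-$. For $y$ of
weight $\mu$ the coaction is
\begin{equation}\label{coaction}
\delta(y)=\sum_\gamma\zeta^{-\gamma\cdot\mu-\gamma\cdot\gamma/2}
\sum_x x\otimes(\tau x^*)^+y ,
\end{equation}
where $x$ runs through a basis of $\ff_\gamma$. This makes sense by
\ref{lusztig}(c).

Over $\BQ(v)$, (\ref{coaction}) is the usual description of quantum group modules
as modules over a Drinfeld double. Let us recall it. As $\ff$ is self-dual there,
a coaction $\delta(y)=1\otimes y+\sum\theta_i\otimes\epsilon_iy+\cdots$ is the
same as a family of operators $\epsilon_i$ which satisfy the relations of $\ff$.
Condition (\ref{yd}) reduces to its value on the generators, which is
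\begin{equation}\label{eps}
\epsilon_i\theta_j-\zeta^{i\cdot j}\theta_j\epsilon_i=
\delta_{ij}(1-\zeta^{-2i\cdot\mu})\quad\text{on the weight }\mu .
\end{equation}
The operators $\theta_i=F_i$ and
$\epsilon_i=(v_i-v_i^{-1})v^{-i\cdot(\mu+i')}E_i$ satisfy these relations, and
their coaction is (\ref{coaction}). The tensor product of crossed modules
corresponds to the coproduct opposite to that of \cite{l}, and (\ref{braiding})
is the braiding given by the $R$-matrix.

Coassociativity, (\ref{yd}) and the compatibility with tensor products are
identities between elements of the free $R$-modules $\dU1_\mu$ or
$\dU1_\mu\otimes\dU1_\nu$. They hold on all finite dimensional modules over
$\BQ(v)$, and these modules separate such elements. So they hold over $R$, and
hence over $k$.

\subsection{Theorem}\label{image}
{\em The functor $\Rep_\zeta\to\YD(A)$ is fully faithful. Its image consists of
the crossed modules all of whose $i$-strings satisfy {\em (\ref{wall})}, for
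every $i$.}

{\bf Proof.} Full faithfulness follows from \ref{rank one}(b), and the necessity
of the condition from \ref{rank one}(a). Conversely, let $M$ satisfy the
condition. We may assume that its weights are $\leq\lambda$. By \ref{rank one}
each $i$-string is a finite $\dU_i$-module. This defines operators $E_i^{(a)}$ on
$M$ which obey the rank one relations. The convex hull of the weights of $M$ is
bounded above and stable under the Weyl group, so $M$ has finitely many weights.

We will use the following remark twice.

$(*)$ {\em An $A$-linear map $M\to M$ which raises weights by $\gamma'$, with
$0\neq\gamma\in\BN[I]$, is zero.}

Indeed, $\gamma\cdot\gamma>0$, so $\langle i,\gamma'\rangle>0$ for some $i$. Now
apply \ref{rank one}(b) to the $i$-strings.

{\em Step 1.} Let $N$ be an $i$-string of $M$. The action map $A\otimes_DN\to M$
is $D$-linear, hence $\dU_i$-linear by \ref{induction} and \ref{rank one}(b). By
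(\ref{ind}), $E_i^{(a)}$ commutes with $F_j^{(c)}$ on $M$ for $j\neq i$.

{\em Step 2.} The free $R$-algebra on the symbols $E_i^{(a)}$, $a>0$, acts on
$M$. Let $J$ be the kernel of its map onto $\ff$. Suppose that some
$x\in J_\gamma$ acts nontrivially, with $|\gamma|$ minimal. The commutation
relations give an identity
$$
xF_j^{(c)}1_\mu=\sum_{t\geq0}F_j^{(c-t)}x_t1_\mu ,\qquad x_0=x,
$$
with $x_t$ of degree $\gamma-tj$. It holds both on $M$ and in $\dU$. In $\dU$ the
left hand side is zero, so $x_t\in J$ by the triangular decomposition. By
minimality $x_t$ acts by zero for $t>0$. Thus $x$ is $A$-linear on $M$, and it
acts by zero by $(*)$. This is a contradiction. By \ref{lusztig}(b), $M$ is an
object of $\Rep_\zeta$.

{\em Step 3.} It remains to compare the given coaction $\delta$ with the coaction
$\delta'$ defined by (\ref{coaction}). Suppose that their components
$M\to A_\gamma\otimes M$ differ, with $|\gamma|$ minimal, and let $f$ be the
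difference. Then $\gamma\neq0$. Subtract the two instances of (\ref{yd}). Only
the terms with $x_{(-1)}$ of degree $\gamma$ survive, and in them
$a_{(1)}=a_{(3)}=1$. So
$$
f(ax)=b(a,-\gamma')\,(1\otimes a)f(x).
$$
Hence $x\mapsto b(x,\gamma')f(x)$ is $A$-linear. Its coordinates in a basis of
$A_\gamma$ vanish by $(*)$. So $f=0$, a contradiction. $\Box$

\subsection{Proof of \ref{main}}
By \ref{phi}, \ref{nonflat} and \ref{omega}, $\Phi$ is a braided tensor
equivalence $\FS(\Omega^L)\to\YD(A)$. By \ref{strings} and \ref{image}, it takes
the integrable sheaves exactly onto the full braided tensor subcategory
$\Rep_\zeta$. $\Box$

\section{Other cases}

\subsection{The small quantum group}\label{small}
Let $k$ be a field, and use $\jmath_{!*}$ at every step of the construction of
$\Omega$. Then $\Omega$ is the middle extension of a rank one local system, and
the sheaves $\Omega(D)\otimes\CL(D,\mu\cdot0)$ are those of \cite{fs}, 3.5. In
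\cite{fs}, factorization is required only for divisors separated by a circle
$|t|=d$. These loci already cover $\CA^\alpha-\{0\}$, so by \ref{descent} the two
definitions give equivalent categories of constructible sheaves.

By \ref{sequences}, $A$ is generated by the $\theta_i$ and has no primitive
elements of higher degree. So it is the algebra $\mathfrak u^-$ of \cite{fs}. It
is self-dual, and its crossed modules are described by (\ref{eps}), which is the
commutation relation of \cite{fs}, Section 12. Thus \ref{phi} and \ref{tensor},
restricted to the objects with finite dimensional $\Phi$, give the equivalence of
\cite{fs}, 1.2, for every $\zeta$ and every field.

Suppose that the datum is of finite type, $k$ has characteristic $0$ and $\zeta$
is not a root of unity. Then $k\otimes_R\ff=\mathfrak u^-$ (\cite{fs}, 18.1), so
$\Omega^L$ is the middle extension by \ref{sequences}. The finite dimensional
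crossed modules are the finite dimensional objects of $\Rep_\zeta$. This proves
the claim in \ref{main}(i).

\subsection{Affine type}\label{affine}
The algebra $\Omega^L$, condition (\ref{integrable}) and Lemma \ref{strings} do
not require finite type. Theorem \ref{main} does. Let $I=\{0,1\}$ be of type
affine $\mathfrak{sl}_2$. Let $k$ be a field of characteristic $2$, and take
$\zeta=1$ and $b=1$.

In $\ff/(v-1)$, the element $z=\theta_0\theta_1-\theta_1\theta_0$ is primitive.
The commutator
$$
[z,\theta_1]=2\bigl(\theta_0\theta_1^{(2)}-\theta_1\theta_0\theta_1
+\theta_1^{(2)}\theta_0\bigr)
$$
commutes with $\theta_1$ by the Serre relation. Hence
$[z,\theta_1^{(n)}]=[z,\theta_1]\,\theta_1^{(n-1)}$ is divisible by $2$. The same
holds for $\theta_0$. So $z$ is a nonzero central primitive element of $A$.

Let $M$ have a basis $x,y$ of weights $0$ and $-\sum_{i\in I}i'$. Let $A_+$ act
by zero, and put
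$$
\delta(x)=1\otimes x,\qquad\delta(y)=1\otimes y+z\otimes x .
$$
This is a coaction because $z$ is primitive, and (\ref{yd}) holds because $z$ is
central. Each nonzero $i$-string of $M$ is $V(0)$. By \ref{phi} and
\ref{strings}, $M=\Phi(\CX)$ for an indecomposable integrable sheaf $\CX$. On a
$\dU_k$-module with just these two weights, all $E_i^{(n)}$ and $F_i^{(n)}$ with
$n>0$ act by zero, so the module decomposes. Thus no equivalence as in
\ref{main} exists for this datum.

\end{document}
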